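\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ii}{{\rm i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{ros}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{Least-area surfaces and Fekete points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{minimal surfaces, vortex crystals, lens spaces, logarithmic energy}
\subjclass[2020]{Primary 53A10, 49Q05; Secondary 76B47, 31C20}

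\begin{abstract}
We describe, for all large $N$, the surfaces of least area in the nonzero mod~$2$ homology class of the round lens space $L(2N,1)$. Each of them has nonorientable genus $N$ and consists of $N$ helicoids of the same handedness, standing on Hopf fibres. The $N$ points of the $2$-sphere below the axes minimize the logarithmic energy up to a bounded error, so they meet the accuracy required in Smale's seventh problem. Up to explicit terms and a bounded error, the rescaled least area equals the ground state energy of $N$ identical point vortices. No nondegeneracy is assumed.
\end{abstract}

\maketitle

Traizet and Weber~\cite{TW05} discovered that parallel helicoids can be assembled into an embedded minimal surface when their axes are balanced and nondegenerate. Freese~\cite{Fre21} extended their construction to axes that do not lie in a plane. Chen and Freese~\cite{CF22} recognized the balance condition as the equation of a \emph{vortex crystal}, a rigidly moving configuration of point vortices, and treated translating and periodic crystals. In all these works a crystal is given in advance, and the number of helicoids per period stays fixed in the limit.

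Here we go in the opposite direction, and we let the number of helicoids tend to infinity. We start from a problem that mentions neither helicoids nor vortices: find the surface of least area in the nonzero mod~$2$ homology class of the lens space $L(2N,1)$. We prove that for large $N$ every solution is made of exactly $N$ helicoids, and that their positions form a ground state of $N$ vortices on the sphere, up to a bounded error in the energy. Vortices on the sphere are recalled in Section~\ref{sec:vortex}. The results are stated in Section~\ref{sec:main}, illustrated in Section~\ref{sec:example}, and proved in Section~\ref{sec:proof}.

A gluing construction would be hard to carry out here. The ground states are not known for large $N$, and neither is their nondegeneracy. We use comparison surfaces instead. The main step is to insert a pair of opposite helicoids into the minimizer. Since this cannot lower the area, the stream function of the surface has a logarithmic modulus of continuity \emph{with sharp constant}. That one inequality fixes the number of helicoids, their handedness and their spacing.

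\medskip

In physics, screw dislocations in layered media have been compared with vortices in superconductors since de Gennes~\cite{dG72}. On the vortex side, the reduction to a Coulomb energy is due to Bethuel, Brezis and H\'elein~\cite{BBH94} for finitely many vortices, and to Sandier and Serfaty~\cite{SS12} for a growing number. Irving and Van Vaerenbergh~\cite{IV24} obtained such a reduction for a class of functionals that includes the area of graphs, with fixed boundary data. Our results carry the comparison to least-area surfaces of unrestricted topology, which are not assumed to be graphs.

\begin{remark}
Bredon and Wood~\cite{BW69} showed that the least genus of a nonorientable surface in $L(2N,1)$ is $N$. One can minimize area in an isotopy class~\cite{MSY82}, but this does not tell whether additional handles would save area. Chac\'on and Johnson~\cite{CJ08} minimized area among singular sections of circle bundles. They found cross-caps along the singular fibres, and left their number open. Minimal surfaces of low genus in lens spaces are studied in~\cite{LWY24}, and mod~$2$ minimizers with boundary appear in~\cite{BK26}. We know of no earlier determination of the genus or the shape of the homological minimizers for large $N$.
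\end{remark}

\section{Vortices on the sphere}\label{sec:vortex}

See~\cite{Are03} for background on vortex crystals. Let $p=(p_1,\dots,p_N)$ be distinct points of the unit sphere $\Sp^2\subset\R^3$. If identical vortices are placed at these points, the velocity of the $i$-th one is proportional to
\[
	F_i=\sum_{j\ne i}\frac{p_j\times p_i}{|p_i-p_j|^2}.
\]
The Hamiltonian of this motion is a multiple of the \emph{logarithmic energy}
\[
	E(p)=-\sum_{i\ne j}\log|p_i-p_j|,
\]
where the sum is over ordered pairs. The stationary crystals, defined by $F_1=\dots=F_N=0$, are the critical points of $E$. The minimizers are called \emph{Fekete points}, and we write $E_N$ for the minimum. Smale's seventh problem~\cite{Sma98} asks for a polynomial-time algorithm that finds $p$ with
\begin{equation}\label{eq:smale}
	E(p)\le E_N+C\log N.
\end{equation}
B\'etermin and Sandier~\cite{BS18} proved that there is a constant $C_{\log}$ with
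\begin{equation}\label{eq:BS}
	E_N=(\tfrac12-\log2)N^2-\tfrac12N\log N+C_{\log}N+o(N).
\end{equation}

\section{Main results}\label{sec:main}

Let $\Z_{2N}$ act on the unit sphere $\Sp^3\subset\C^2$ by multiplication with $e^{\ii\pi/N}$, and let $M=\Sp^3/\Z_{2N}=L(2N,1)$. The Hopf fibration descends to $M$, and we identify the set of fibres with $\Sp^2$. We have $H_2(M;\Z_2)=\Z_2$. A \emph{minimizer} is a mod~$2$ cycle of least area in the nonzero class. Minimizers exist, and they are smooth embedded minimal surfaces.

\begin{theorem}[Shape of the minimizers]\label{thm:shape}
There are constants $N_0,c,C>0$ with the following property. Let $N\ge N_0$, let $S\subset M$ be a minimizer, and let $\Sigma\subset\Sp^3$ be its lift. Then there are $N$ points $p_1,\dots,p_N\in\Sp^2$ such that:
\begin{enumerate}
	\item Over the disc of radius $2/N$ around each $p_j$, the surface $S$ is a M\"obius band. Over the rest of $\Sp^2$ it is a smooth section. Hence $S$ has nonorientable genus $N$, and $\Sigma$ is a connected embedded minimal surface of genus $(N-1)^2$.

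	\item As $N\to\infty$, the surface $\Sigma$, dilated by $N$ around any point of the fibre over $p_j$, converges smoothly on compact sets, up to rigid motions, to a helicoid of period $2\pi$ whose axis is that fibre. The convergence is uniform in $j$ and $S$. All the helicoids have the same handedness.

	\item The points $p_j$ are at least $c/\sqrt N$ apart, and every point of $\Sp^2$ is within $C/\sqrt N$ of one of them.

	\item $|F_j|\le C\log N$ for every $j$.
\end{enumerate}
\end{theorem}

By (3), the largest terms in $F_j$ have size $\sqrt N$. So (4) says that the balance equation holds at every helicoid, with relative error $O(N^{-1/2}\log N)$. By (1) and~\cite{BW69}, the surfaces of least area also have least genus.

The next theorem identifies the crystal. Put
\[
	\kappa_N=(\tfrac12+\log2)N^2+N\log N+\tfrac12N+\tfrac12\log N.
\]
For distinct points $q=(q_1,\dots,q_N)$ of $\Sp^2$, let $P_q$ be a homogeneous polynomial of degree $N$ on $\C^2$ that vanishes on the fibres over $q$. The surface $\{\re P_q=0\}\subset\Sp^3$ descends to a surface $S_q\subset M$ in the nonzero class.

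\begin{theorem}[Area and energy]\label{thm:area}
With $S$ and $p$ as in Theorem~\ref{thm:shape}, we have
\begin{equation}\label{eq:main}
	E(p)\le E_N+C
	\qquad\text{and}\qquad
	\Big|\frac{N^2}{\pi}\area(S)-E_N-\kappa_N\Big|\le C.
\end{equation}
Conversely, if $q$ is a configuration of Fekete points, then $\area(S_q)\le\area(S)+C/N^2$.
\end{theorem}

Since $\area(\Sigma)=2N\area(S)$, the expansion~\eqref{eq:BS} gives the following.

\begin{corollary}\label{cor:area}
$\area(\Sigma)=2\pi N+\pi\log N+\pi(1+2C_{\log})+o(1)$.
\end{corollary}

\begin{remark}
The first inequality in~\eqref{eq:main} is stronger than~\eqref{eq:smale}. It does not solve Smale's problem, because we give no algorithm for finding $S$. The threshold $N_0$ comes from a compactness argument and is not explicit.
\end{remark}

\section{Examples}\label{sec:example}

\begin{example}[One or two vortices]
For $N=1$, the surface $S_q$ is a projective plane of area $2\pi$. For two antipodal points, $\{\re(z_1z_2)=0\}$ is a Clifford torus, and $S_q$ is a Klein bottle of area $\pi^2/2$. The values of $N^2\area(S_q)/\pi$ are $2$ and $6.28\ldots$, while those of $E_N+\kappa_N$ are $1.69\ldots$ and $6.11\ldots$. These cases are not covered by our theorems, but the error is already small. \qed
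\end{example}

\begin{example}[The triangular lattice]
By~\cite{BS18}, we have
\[
	C_{\log}\le 2\log2+\tfrac12\log\tfrac23+3\log\frac{\sqrt\pi}{\Gamma(1/3)}=-0.0556\ldots,
\]
with equality if and only if the triangular lattice minimizes the renormalized energy of~\cite{SS12}. Computer-assisted proofs of this minimality were recently announced in~\cite{OAI26} and~\cite{MS26}. Granting them, the constant term in Corollary~\ref{cor:area} is $2.792\ldots$, the value given by an Abrikosov lattice of helicoids. Our proofs do not use these announcements. \qed
\end{example}

\section{Proofs}\label{sec:proof}

From now on $N$ is large. The letters $c$, $C$ and the symbols $O$, $o$ refer to bounds that do not depend on $N$ or on the minimizer.

\subsection{Setting}

We dilate everything by $N$. Then $M$ is a circle bundle with fibres of length $\pi$ over a sphere $B\subset\R^3$ of diameter $N$. We keep writing $E(p)$ for the energy measured on the unit sphere. Let $K$ be the unit Killing field along the fibres and $\alpha$ its dual form, so that the metric is $g_B+\alpha^2$. We orient $B$, with area form $\omega$, so that
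\[
	d\alpha=-b\,\omega,\qquad b=2/N.
\]

Distances $|x-y|$ on $B$ are chordal. The disc $D_r(x)=\{z:|z-x|<r\}$ has area $\pi r^2$. Stereographic projection gives
\begin{gather}
	\Delta_z\log|z-x|=2\pi\delta_x-\frac2{N^2},\qquad
	\Big|\nabla_z\log\frac{|z-x|}{|z-y|}\Big|=\frac{|x-y|}{|z-x||z-y|},\label{eq:green}\\
	\operatorname*{mean}_{z\in\partial D_r(x)}\log|z-y|-\log|x-y|
	=\log^+\frac r{|x-y|}+\frac12\log\Big(1-\frac{\min(r,|x-y|)^2}{N^2}\Big).\label{eq:mean}
\end{gather}
Around any $x\in B$ we have polar coordinates $r=|z-x|$ and $\theta$, and a fibre coordinate $t\in\R/\pi\Z$ with $\alpha=dt-r^2d\theta/N$. On bounded sets of such a chart, the metric differs from the flat metric of $\C\times\R/\pi\Z$ by $O(1/N)$ in every $C^k$. The helicoids $H_\pm=\{t=\pm\theta\}$, completed by their axis, are open M\"obius bands in $\C\times\R/\pi\Z$.

The double cover $\tilde M=\Sp^3/\Z_N$ has fibres of length $2\pi$. A cycle represents the nonzero class exactly when its lift bounds a set $\Omega\subset\tilde M$ that the deck transformation maps to its complement. We call such sets \emph{admissible}. Existence, regularity and compactness of minimizers thus follow from the theory of perimeter minimizers~\cite{Mag12}. Note that a minimizer meets every fibre.

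Suppose that $S$ is the image of a section $u$ over some region of $B$. Define a vector field $X$ by $i_X\omega=u^*\alpha$. Let $\xi=X^\perp$ be its rotation by a right angle, which is the vector dual to $u^*\alpha$, and put $W=\sqrt{1+|X|^2}$. Then $\dv X=-b$, the area element of $S$ is $W\omega$, and the unit normal $n$ satisfies $\langle n,K\rangle^2=W^{-2}$.

Let $Y$ be a Killing field of $B$, and let $d\psi=b\,i_Y\omega$. The sum $\hat Y$ of the horizontal lift of $Y$ and $\psi K$ preserves $\alpha$, so it is a Killing field of $M$. Along $S$, it is the sum of the lift of $Y$ tangent to $S$ and $(\psi-\xi\cdot Y)K$. Hence its flux across the curve of $S$ over $\gamma\subset B$ is
\begin{equation}\label{eq:flux}
	\int_\gamma J\cdot\nu\,ds,\qquad J=WY+(\psi-\xi\cdot Y)\,\xi/W,
\end{equation}
where $\nu$ is the unit normal of $\gamma$. As $S$ is minimal, the flux across the boundary of any piece of $S$ vanishes.

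\subsection{The local picture}

We rely on the following classification.

\begin{ros}[Ros~\cite{Ros06}]
Let $T$ be a nontrivial translation of $\R^3$. A connected, properly embedded surface in $\R^3/T$ that minimizes area mod~$2$ is either planar or a quotient of a helicoid.
\end{ros}

Let $a_0=\int_{|z|<1}\sqrt{1+|z|^{-2}}$ be the area of $H_\pm$ over the unit disc. The proof of the next lemma is a second variation computation, given in Appendix~\ref{app:core}.

\begin{lemma}\label{lem:core}
Let $S'$ be a surface in the flat space $\C\times\R/\pi\Z$ that is sufficiently $C^2$-close to $H_\pm$ over $\{|z|<2\}$. Then there is a point $a\in\C$ such that the area of $S'$ over $\{|z-a|<1\}$ is at least $a_0$. Moreover, $a\to0$ as $S'\to H_\pm$.
\end{lemma}

\begin{proposition}\label{prop:local}
For each minimizer $S$ there are finitely many points $p_j\in B$ and signs $\sigma_j$ such that, as $N\to\infty$:
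\begin{enumerate}
	\item The least distance between the $p_j$ tends to infinity.
	\item In suitable charts around $p_j$, the surface $S$ converges smoothly on compact sets to $H_{\sigma_j}$, uniformly in $j$.
	\item Over $B'=B\setminus\bigcup_jD_1(p_j)$, the surface $S$ is a section with $|X|\le2$.
	\item The area of $S$ over $D_1(p_j)$ is at least $a_0-C/N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take any sequence of minimizers with $N\to\infty$, and charts with any centres. A subsequence converges smoothly, with multiplicity one, to a mod~$2$ minimizer $S_\infty$ in $\C\times\R/\pi\Z$ that meets every fibre. Replace its admissible set by $\{0<t<\pi\}$ over a disc of radius $R$. This shows that $S_\infty$ has area at most $\pi R^2+2\pi^2R$ over the disc.

Each component of $S_\infty$ is minimizing, so Ros' theorem applies to it. Some component is not a vertical cylinder, and every such component covers the whole plane $\C$. The area bound allows only one of them, and rules out tilted planes and helicoids with several sheets. A vertical cylinder would intersect this component. So $S_\infty$ is a horizontal plane or a translate of $H_\pm$.

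Let $\Gamma\subset B$ be the set over which $S$ has a vertical tangent plane. If the centres lie in $\Gamma$, the limit is a helicoid with axis over the origin. Conversely, if the limit is a helicoid, then $\Gamma$ has points tending to its axis, since a M\"obius band does not cover a disc. Hence $\Gamma$ splits into clusters whose diameters tend to $0$ and whose mutual distances tend to infinity. Any choice of one point $p_j$ within $o(1)$ of each cluster satisfies (1)--(3).

We choose $p_j$ by applying Lemma~\ref{lem:core} in a chart around the cluster. The metric is flat up to $O(1/N)$, and $D_1(p_j)$ differs from the Euclidean disc of the chart by $O(N^{-2})$. This gives (4).
\end{proof}

We call the discs $D_1(p_j)$ the \emph{cores}. At this stage we know nothing about their number or their signs.

\subsection{The stream function}

Take $Y=0$ and $\psi=1$ in~\eqref{eq:flux}. The flux of $K$ vanishes across the boundary of every disc, including the cores. So there is a single-valued function $V$ on $B'$ with
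\[
	\nabla V=X/W.
\]
We extend $V$ to $B$ with bounded Lipschitz constant.

\begin{proposition}\label{prop:dipole}
For all $x,y\in B$ we have
\begin{equation}\label{eq:dipole}
	|V(x)-V(y)|\le\log(1+|x-y|)+C.
\end{equation}
\end{proposition}

\begin{proof}
Fix a large constant $L$. Since $V$ is Lipschitz and the cores are far apart, we may assume that $x$ and $y$ are at distance at least $L$ from each other and from all cores. Let $\vartheta\colon B\setminus\{x,y\}\to\R/2\pi\Z$ be the harmonic conjugate of $\log(|z-x|/|z-y|)$. Put $B_0=B\setminus(D_1(x)\cup D_1(y))$, and let $S_0$ be the part of $S$ over $B_0$. Green's formula gives
\[
	\int_{B_0}|\nabla\vartheta|^2=4\pi\log|x-y|+O(1).
\]

Over $B_0$, translate the admissible set $\Omega$ along the fibres by $\pm\vartheta$. Over the two discs, leave it unchanged. The result is admissible, and the new boundary created over the two circles has bounded area. The translation multiplies the area element of $S_0$ by
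\[
	\big|n\mp\langle n,K\rangle\nabla\vartheta\big|
	\le1\pm\langle K,\nabla^S\vartheta\rangle+\tfrac12\langle n,K\rangle^2|\nabla\vartheta|^2,
\]
where $\nabla^S$ is the gradient along $S$. Since $S$ is a minimizer,
\begin{equation}\label{eq:compare}
	\Big|\int_{S_0}\langle K,\nabla^S\vartheta\rangle\Big|
	\le\frac12\int_{S_0}\langle n,K\rangle^2|\nabla\vartheta|^2+C.
\end{equation}

Consider the right side. Over $B'$, the measure $\langle n,K\rangle^2\,d\area$ equals $\omega/W\le\omega$. Over a core, its total mass tends to $\int_{|z|<1}(1+|z|^{-2})^{-1/2}<\pi/\sqrt2$. If $L$ is large, then by~\eqref{eq:green} the function $|\nabla\vartheta|^2$ varies on each core by a factor less than $\sqrt2$. So the right side is at most $\frac12\int_{B_0}|\nabla\vartheta|^2+C\le2\pi\log|x-y|+C$.

Consider the left side. Over $B'$, the integrand times the area element is $dV\wedge d\vartheta$. On a core, $\vartheta$ has a real-valued branch, and the tangential part of $K$ is divergence free on $S$. So the integral over this part of $S$ is $-\oint\vartheta\,dV$, which is also the integral of $dV\wedge d\vartheta$ over the core. The left side is therefore
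\[
	\Big|\int_{B_0}dV\wedge d\vartheta\Big|=2\pi|V(x)-V(y)|+O(1).\qedhere
\]
\end{proof}

Next we compare $V$ with a Coulomb potential. The outward flux of $X$ across $\partial D_1(p_j)$ is $\oint u^*\alpha=\pi(2\sigma_j-b)$. By solving a Neumann problem in each core, we extend $X$ to a uniformly bounded field on $B$ with
\[
	\dv X=2\sum_j\sigma_j\mathbf 1_{D_1(p_j)}-b.
\]
Integrating over $B$ gives
\begin{equation}\label{eq:degree}
	\sum_j\sigma_j=N.
\end{equation}
Let $\lambda_j$ be the $C^1$ function that equals $\log|z-p_j|$ outside $D_1(p_j)$ and satisfies $\Delta\lambda_j=2\cdot\mathbf 1_{D_1(p_j)}-2/N^2$. Note that $\lambda_j=\log(1+|z-p_j|)+O(1)$. With $Z=X-\nabla V$, we have
\begin{equation}\label{eq:poisson}
	\Delta V=\sum_j\sigma_j\Delta\lambda_j-\dv Z.
\end{equation}

Put
\[
	d=\min\big(\sqrt N,\ \min_{i\ne j}|p_i-p_j|\big),\qquad
	\ell(z)=\min\big(d,\ \min_j|z-p_j|\big).
\]
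Then $d\to\infty$. On $B'$, the function $V$ solves $\dv\big(\nabla V/\sqrt{1-|\nabla V|^2}\big)=-b$, and $|\nabla V|\le2/\sqrt5$. This equation is uniformly elliptic. If $\ell(z)\ge4$, we apply the two-dimensional interior gradient estimate~\cite[Theorem~12.4]{GT} on $D_{\ell(z)/2}(z)$, in a conformal chart, and bound the oscillation by~\eqref{eq:dipole}. Since $b\ell\le2/\ell$, and $|Z|\le C|\nabla V|^3$ on $B'$, we obtain on all of $B$
\begin{equation}\label{eq:gradient}
	|\nabla V|\le C\,\frac{\log(2+\ell)}{1+\ell},\qquad |Z|\le C(1+\ell)^{-5/2}.
\end{equation}

For a disc $D\subset B$, or for $D=B$, define
\[
	G_D(z)=\frac1{2\pi}\int_D\nabla_y\log|z-y|\cdot Z(y)\,dy.
\]
Then $\Delta G_D=-\dv Z$ in $D$. For $z\in D$, \eqref{eq:gradient} gives
\begin{equation}\label{eq:G}
	|G_D(z)|\le C\sum_{j}\frac1{1+|z-p_j|}+Cd^{-5/2}\operatorname{diam}D,
\end{equation}
where the sum is over the $p_j$ within distance $d$ of $D$.

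\subsection{Counting the helicoids}

\begin{proposition}\label{prop:count}
All signs $\sigma_j$ are positive, there are exactly $N$ cores, and $d\ge c\sqrt N$.
\end{proposition}

\begin{proof}
Fix $R\ge2$ and $x\in B$, and let $D=D_{2Rd}(x)$. At most $CR^2$ points $p_j$ lie in $D_{3Rd}(x)$, and at most one of them is closer than $d/2$ to a given point. So~\eqref{eq:G} gives $|G_D|\le C$ on $D$ once $N$ is large in terms of $R$, with $C$ independent of $R$.

Let $\sum'$ denote the sum over the cores that meet $D$, and put $m=\sum'\sigma_j$. By~\eqref{eq:poisson} and~\eqref{eq:degree}, the function
\[
	h=V-{\sum}'\sigma_j\lambda_j-G_D-\frac{N-m}2\log\Big(1-\frac{|z-x|^2}{N^2}\Big)
\]
is harmonic in $D$. Hence, in $D$,
\begin{equation}\label{eq:local}
	V(z)={\sum}'\sigma_j\lambda_j(z)-\frac{|z-x|^2}{2N}+h(z)+O(1),
\end{equation}
where the error bound is independent of $R$.

\emph{Step 1. For fixed $R$ and large $N$, the $p_j$ in $D_{Rd}(x)$ have the same sign.} Use~\eqref{eq:local} with a larger constant $R'$ in place of $R$. At any point of $D_{R'd}(x)$, all but at most one of the $\lambda_j$ in the sum equal $\log d+O_{R'}(1)$. The remaining one lies between $-C$ and $\log d+C$. Together with~\eqref{eq:dipole}, this shows that the oscillation of $h$ on $D_{R'd}(x)$ is at most $3\log d+O_{R'}(1)\le4\log d$. If $R'/R$ is large enough, the oscillation of $h$ on $D_{Rd}(x)$ is then at most $\frac12\log d$.

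At $p_j$, the sum in~\eqref{eq:local} equals $(m-\sigma_j)\log d+O_{R'}(1)$. So two points of opposite signs in $D_{Rd}(x)$ would have values of $V$ that differ by at least $\frac32\log d-O_{R'}(1)$. This contradicts~\eqref{eq:dipole}.

\emph{Step 2.} Take $x=p_i$. By Step~1, applied with $3R$, all signs in~\eqref{eq:local} equal $\sigma_i$. Subtract the value at $p_i$ from the mean over $\partial D_{Rd}(p_i)$. The function $h$ drops out, and~\eqref{eq:mean} gives
\[
	\sigma_i\big(\operatorname{mean}V-V(p_i)\big)
	\ge\log(Rd)+\sum_{j\ne i}\log^+\frac{Rd}{|p_i-p_j|}-\sigma_i\frac{R^2d^2}{2N}-C.
\]
By~\eqref{eq:dipole}, the left side is at most $\log(Rd)+C$. So there is a constant $C_0$, independent of $R$, such that for large $N$
\begin{equation}\label{eq:lieb}
	\sum_{j\ne i}\log^+\frac{Rd}{|p_i-p_j|}\le\sigma_i\frac{R^2d^2}{2N}+C_0.
\end{equation}

If $d<\sqrt N$, take $p_i$ in a closest pair and $\log R=C_0+2$. Then~\eqref{eq:lieb} gives $d^2\ge4N/R^2$. So $d\ge c\sqrt N$ in all cases. Now take $R$ with $R^2c^2>2C_0$. For $\sigma_i=-1$ the right side of~\eqref{eq:lieb} would be negative. Hence all signs are positive, and~\eqref{eq:degree} gives the number of cores.
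\end{proof}

\begin{remark}
Step~2 adapts an argument of Lieb for the separation of Coulomb ground states; see~\cite{RS15}. The coefficient $1$ of the logarithm in~\eqref{eq:dipole} is essential, because the two terms $\log(Rd)$ have to cancel.
\end{remark}

Propositions~\ref{prop:local} and~\ref{prop:count} prove Theorem~\ref{thm:shape}(1) and~(2). Indeed, $S$ is a sphere with $N$ cross-caps, so $\chi(\Sigma)=2N(2-N)$. Moreover, $\Sigma$ is connected, because any two closed minimal surfaces in $\Sp^3$ intersect~\cite{Fra66}.

\subsection{Regular configurations}

For $N$ distinct points $p_j\in B$, write
\[
	U=\sum_j\log|z-p_j|,\qquad U_i=U-\log|z-p_i|,\qquad w_i=\nabla U_i(p_i).
\]
Then $\Delta U=2\pi\sum\delta_{p_j}-b$ and $|F_i|=N|w_i|/2$. We call the configuration \emph{$\Lambda$-regular} if
\[
	U_i(z)\le U_i(p_i)+\Lambda\qquad\text{for all $z\in B$ and all $i$.}
\]
In other words, moving one point lowers the energy by at most $2\Lambda$. Fekete points are $0$-regular and have $w_i=0$.

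The points of a minimizer are $C$-regular. Indeed, $d\ge c\sqrt N$ and~\eqref{eq:G} give $|G_B|\le C$, while~\eqref{eq:poisson} gives
\begin{equation}\label{eq:global}
	V=\sum_j\lambda_j+G_B+\text{const}.
\end{equation}
Therefore, by~\eqref{eq:dipole},
\[
	U_i(z)-U_i(p_i)\le V(z)-V(p_i)-\log(1+|z-p_i|)+C\le C.
\]

We will compare $U$ near each point with the radial function
\[
	U_\circ(r)=\log r+\frac{N-1}2\log\Big(1-\frac{r^2}{N^2}\Big).
\]
It satisfies $\Delta U_\circ=2\pi\delta-b$ away from the antipode, and
\begin{equation}\label{eq:radial}
	|\nabla U_\circ|=\frac1r-\frac rN+O\Big(\frac r{N^2}\Big)\qquad\text{for $r\le\sqrt N$.}
\end{equation}

\begin{lemma}\label{lem:regular}
For a $\Lambda$-regular configuration there are constants $c\le1/4$ and $C$, depending only on $\Lambda$, such that the following holds with $\rho=c\sqrt N$.
\begin{enumerate}
	\item The discs $D_{4\rho}(p_i)$ are disjoint, and the discs $D_{C\sqrt N}(p_i)$ cover $B$.
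	\item On $D_{2\rho}(p_i)$ we have $U=U_\circ(|z-p_i|)+h_i$, where $h_i$ is harmonic, $\nabla h_i(p_i)=w_i$, $|\nabla h_i|\le C/\sqrt N$ and $|\nabla^2h_i|\le C/N$.
	\item Outside the discs $D_\rho(p_i)$ we have $|\nabla U|\le C/\sqrt N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Average $U_i$ over $\partial D_{\sqrt N}(p_i)$. By~\eqref{eq:mean}, $\log^+(\sqrt N/|p_i-p_j|)\le\Lambda+1$ for $j\neq i$. This proves the separation. On $D_{4\rho}(p_i)$, the function $h_i$ is harmonic and at most $h_i(p_i)+C$. Harnack's inequality gives $|h_i-h_i(p_i)|\le C$ on $D_{3\rho}(p_i)$, and (2) follows.

Put $e_i=U_i(p_i)+\log\sqrt N$. Then $U\ge e_i-C$ on $\partial D_\rho(p_i)$, and
\begin{equation}\label{eq:upper}
	U(z)\le e_i+\log\big(|z-p_i|/\sqrt N\big)+\Lambda\qquad\text{for all $z$.}
\end{equation}
Let $y$ lie outside the discs $D_\rho(p_i)$. Since $\Delta|z-y|^2\le4$, the function $U(z)+\log(1+|z-y|^2/4N)$ is superharmonic outside these discs. Its minimum over that region is attained on some circle $\partial D_\rho(p_i)$. Hence
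\[
	e_i+\log\big(1+|y-p_i|^2/N\big)-C\le U(y).
\]
Comparing with~\eqref{eq:upper}, we get $|y-p_i|\le C\sqrt N$, which completes (1). We also get $U\le U(y)+C$ on $D_{\rho/2}(y)$. There $\Delta U=-b$, so Harnack's inequality gives (3).
\end{proof}

This proves Theorem~\ref{thm:shape}(3).

\subsection{Balance}

The next proposition is Theorem~\ref{thm:shape}(4).

\begin{proposition}\label{prop:balance}
The points of a minimizer satisfy $|w_i|\le C(\log N)/N$.
\end{proposition}

\begin{proof}
Consider the annuli $A=D_{2\rho}\setminus D_{\rho/4}$ and $A'=D_\rho\setminus D_{\rho/2}$ around $p_i$. For $z,z'\in A$, \eqref{eq:green} gives
\[
	|G_B(z)-G_B(z')|\le\frac1{2\pi}\int_B\frac{|z-z'|\,|Z(y)|}{|z-y||z'-y|}\,dy.
\]
By~\eqref{eq:gradient}, the disc $D_{\rho/8}(p_j)$ contributes at most $C\sqrt N/|z-p_j|^2$. These terms add up to $O(N^{-1/2}\log N)$. Outside these discs $|Z|\le CN^{-5/4}$, which contributes $O(N^{-3/4}\log N)$. So $\osc_AG_B\le CN^{-1/2}\log N$.

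On $A$ we have $X-\nabla U=\nabla G_B+Z$ by~\eqref{eq:global}, and $\Delta G_B=-\dv Z$. Caccioppoli's inequality gives
\begin{equation}\label{eq:L2}
	\int_{A'}|X-\nabla U|^2\le C\,\frac{\log^2N}N.
\end{equation}

Let $Y$ be a Killing field of $B$ with $|Y|\le1$ and $|Y(p_i)|=1$, and choose $\psi$ with $\psi(p_i)=0$. Then $|\psi|\le C/\sqrt N$ on $A$. The flux of $J$ across each circle $\partial D_r(p_i)$ in $A'$ vanishes. We compare $J$ with
\[
	J_0=\big(1+\tfrac12|\xi_0|^2\big)Y+(\psi-\xi_0\cdot Y)\,\xi_0,\qquad\xi_0=(\nabla U)^\perp.
\]
Away from the points $p_j$, the field $\xi_0$ has divergence $0$ and curl $-b$. Since $Y$ is Killing, we get $\dv J_0=-b\,\omega(Y,\xi_0)+d\psi(\xi_0)=0$. So the flux of $J_0$ across $\partial D_r(p_i)$ does not depend on $r\le\rho$. Insert $\nabla U=\nabla U_\circ+w_i+O(r)$ and let $r\to0$. The terms $\frac12|\xi_0|^2Y$ and $-(\xi_0\cdot Y)\xi_0$ each contribute $\pi\,w_i\cdot Y(p_i)$, and the others contribute nothing. So this flux is $2\pi\,w_i\cdot Y(p_i)$.

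On $A'$ we have $|\nabla U|\le CN^{-1/2}$ and $|X|\le CN^{-1/2}\log N$. Hence
\[
	|J-J_0|\le C\big(N^{-1/2}|X-\nabla U|+|X-\nabla U|^2+N^{-2}\log^4N\big).
\]
Averaging over $r\in[\rho/2,\rho]$ and using~\eqref{eq:L2}, we obtain
\[
	|w_i\cdot Y(p_i)|\le\frac C{\sqrt N}\int_{A'}|J-J_0|\le C\,\frac{\log N}N.
\]
The direction of $Y(p_i)$ is arbitrary.
\end{proof}

\subsection{Area}

For a vector $\eta$, put $\Phi(\eta)=\sqrt{1+|\eta|^2}$ and $\Psi(\eta)=\Phi(\eta)-1-\frac12|\eta|^2$. Then
\begin{equation}\label{eq:Psi}
	|\Psi|\le C|\eta|^4,\qquad|D\Psi|\le C|\eta|^3,\qquad|D^2\Psi|\le C\min(1,|\eta|^2).
\end{equation}

The set $\{\re P_p>0\}$ is admissible, because $P_p(e^{\ii\pi/N}\,\cdot)=-P_p$. Away from the points $p_j$, the surface $S_p$ is the section on which $\arg P_p$ is constant mod $\pi$. We have $K(\arg P_p)=1$ and $\log|P_p|=U+\text{const}$. By the Cauchy--Riemann equations, this section has slope $|\nabla U|$. Hence
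\[
	\area(S_p)=\int_B\Phi(\nabla U).
\]

\begin{proposition}\label{prop:model}
If $p$ is $\Lambda$-regular and $|w_i|\le\Lambda(\log N)/N$ for all $i$, then
\[
	\area(S_p)=\pi\big(E(p)+\kappa_N\big)+O_\Lambda(1).
\]
Moreover, the area of $S_p$ over each $D_1(p_i)$ is $a_0+O_\Lambda(1/N)$.
\end{proposition}

\begin{proof}
Write $\Phi=1+\frac12|\eta|^2+\Psi$. We integrate outside the discs $D_\delta(p_i)$, and drop terms that vanish as $\delta\to0$ with $N$ fixed. The constant term gives $\pi N^2$.

For the quadratic term, we have $\int_B\log|z-p_j|=\pi N^2(\log N-\frac12)$, and
\[
	\sum_iU_i(p_i)=N(N-1)\log(N/2)-E(p).
\]
So Green's formula gives
\begin{align}
	\frac12\int|\nabla U|^2
	&=\frac b2\int_BU-\pi N\log\delta-\pi\sum_iU_i(p_i)\nonumber\\
	&=\pi\Big(E(p)+(\log2-\tfrac12)N^2+N\log\frac N2-N\log\delta\Big).\label{eq:quadratic}
\end{align}

It remains to integrate $\Psi(\nabla U)$. The region outside the discs $D_\rho(p_i)$ contributes $O(1)$, by~\eqref{eq:Psi} and Lemma~\ref{lem:regular}(3). On $D_\rho(p_i)$ we expand $\Psi(\nabla U_\circ+\nabla h_i)$ around $\nabla U_\circ$. The linear term integrates to zero on each circle, because $D\Psi(\nabla U_\circ)$ is radial and $h_i$ is harmonic. Since $|\nabla h_i|\le C(\log N+r)/N$, the remainder is at most
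\[
	C\int_0^\rho\min(1,r^{-2})\,\frac{\log^2N+r^2}{N^2}\,r\,dr=O(1/N).
\]

Now regard $\Psi$ as a function of $|\eta|$. By~\eqref{eq:radial},
\[
	\Psi(\nabla U_\circ)=\Psi\Big(\frac1r\Big)-\Psi'\Big(\frac1r\Big)\Big(\frac rN+O\Big(\frac r{N^2}\Big)\Big)+O(N^{-2}).
\]
The first term contributes
\[
	2\pi\int_\delta^\rho\Big(\sqrt{1+r^2}-r-\frac1{2r}\Big)dr=\pi\big(\tfrac12+\log2+\log\delta\big)+O(1/N).
\]
We have $\Psi'(1/r)=-\frac12r^{-3}+O(r^{-5})$ for $r\ge1$, and $|\Psi'(1/r)|\le1/r$. So the other terms contribute $\pi(\log N)/(2N)+O(1/N)$. Summing over the $N$ discs and adding $\pi N^2$ and~\eqref{eq:quadratic} gives the formula.

For the last claim, expand $\Phi(\nabla U_\circ+\nabla h_i)$ on $D_1(p_i)$. The linear term vanishes as before, the remainder is $O(|\nabla h_i|^2)=O(1/N)$, and $|\nabla U_\circ|=1/r+O(1/N)$.
\end{proof}

\begin{proposition}\label{prop:lower}
If $S$ is a minimizer with points $p$, then $\area(S)\ge\area(S_p)-C$.
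\end{proposition}

\begin{proof}
Over each of the $N$ cores, the area of $S$ is at least that of $S_p$ minus $C/N$. This follows from Propositions~\ref{prop:local}(4) and~\ref{prop:model}.

On $B'$, both $X$ and $\nabla U$ are bounded. So by convexity
\[
	\Phi(X)\ge\Phi(\nabla U)+D\Phi(\nabla U)\cdot(X-\nabla U)+c\,|X-\nabla U|^2.
\]
The field $X-\nabla U$ is divergence free on $B'$. Since all $\sigma_j=1$, it has zero flux across each boundary circle. It is therefore $L^2$-orthogonal to $\nabla V_0$ for every Lipschitz function $V_0$ that is constant on each of these circles. Subtracting $\nabla V_0$ from $D\Phi(\nabla U)$ and completing the square, we get
\begin{equation}\label{eq:dual}
	\int_{B'}\Phi(X)\ge\int_{B'}\Phi(\nabla U)-C\int_{B'}|D\Phi(\nabla U)-\nabla V_0|^2.
\end{equation}

Let $\chi$ be the radial Lipschitz function that vanishes for $r\ge\rho$ and has gradient $D\Psi(\nabla U_\circ)$ for $1\le r\le\rho$. Let $\zeta$ be a smooth cutoff with $\zeta(1)=1$ and $\zeta(r)=0$ for $r\ge2$. With $r_i=|z-p_i|$, take
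\[
	V_0=U+\sum_i\Big(\chi(r_i)-\zeta(r_i)\big(h_i-h_i(p_i)\big)\Big).
\]
This function is constant on each circle $r_i=1$. On $D_\rho(p_i)\cap B'$ we have
\[
	D\Phi(\nabla U)-\nabla V_0=D\Psi(\nabla U)-D\Psi(\nabla U_\circ)+\nabla\big(\zeta\,(h_i-h_i(p_i))\big)=O\big(r_i^{-2}N^{-1/2}\big),
\]
by~\eqref{eq:Psi} and Lemma~\ref{lem:regular}. Outside these discs the difference is $D\Psi(\nabla U)=O(N^{-3/2})$. So the last integral in~\eqref{eq:dual} is $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Let $q$ be Fekete points. Proposition~\ref{prop:model} applies to $q$, and by Proposition~\ref{prop:balance} it also applies to $p$. Together with Proposition~\ref{prop:lower} and the minimality of $S$, it gives
\[
	\pi\big(E(p)+\kappa_N\big)-C\le\area(S)\le\area(S_q)\le\pi\big(E_N+\kappa_N\big)+C.
\]
Since $E(p)\ge E_N$, any two of these four numbers differ by at most $2C$. Undoing the dilation divides areas by $N^2$.
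\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:core}}\label{app:core}

By reflection, it suffices to consider $H_+$. We parametrize $S'$ by
\[
	(s,t)\mapsto\big(e^{\ii t}(s+\ii f(s,t)),\,t\big),\qquad f(-s,t+\pi)=-f(s,t),
\]
where $|s|\le3/2$ and $f$ is small in $C^2$. To first order, translating $H_+$ by $(a,\tau)\in\C\times\R$ gives $f=\im(e^{-\ii t}a)-\tau s$. By the Implicit Function Theorem, after a small translation of $S'$ we have
\begin{equation}\label{eq:normal}
	\int_0^{2\pi}f(0,t)e^{\ii t}\,dt=0\qquad\text{and}\qquad\int_0^{2\pi}f(1,t)\,dt=0.
\end{equation}
We show that the area of $S'$ over the unit disc is then at least $a_0$.

This area is the integral of $\sqrt{1+f_s^2+(s+f_t+ff_s)^2}$ over the region $s\ge0$, $s^2+f^2<1$, $0\le t<2\pi$. With $v=\sqrt{1+s^2}$, the integrand is
\[
	v+\frac sv(f_t+ff_s)+\frac{f_s^2}{2v}+\frac{f_t^2}{2v^3}+O\big((|f|+|\nabla f|)^3\big).
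\]
We first integrate over $0\le s\le1$. The term linear in $f_t$ drops out, and
\[
	\int_0^1\frac sv\,ff_s\,ds=\frac{f(1,t)^2}{2\sqrt2}-\int_0^1\frac{f^2}{2v^3}\,ds.
\]
Then we remove the strip where $s^2+f^2\ge1$. Up to a factor $1+O(\|f\|_{C^1})$, it has width $f(1,t)^2/2$ and the integrand there is $\sqrt2$. Using the trace inequality for the error, the area is
\[
	a_0+\tfrac12Q(f)+O\big(\|f\|_{C^1}\|f\|_{H^1}^2\big),
\]
where
\[
	Q(f)=\int_0^{2\pi}\!\!\int_0^1\Big(\frac{f_s^2}v+\frac{f_t^2-f^2}{v^3}\Big)ds\,dt-\frac1{\sqrt2}\int_0^{2\pi}f(1,t)^2\,dt.
\]
So it suffices to prove $Q(f)\ge c\|f\|_{H^1}^2$.

The form $Q$ splits over Fourier modes in $t$. A mode $g(s)e^{\ii kt}$ contributes $2\pi$ times
\[
	Q_k(g)=\int_0^1\Big(\frac{|g'|^2}v+(k^2-1)\frac{|g|^2}{v^3}\Big)ds-\frac{|g(1)|^2}{\sqrt2}.
\]
\begin{itemize}
	\item If $k=0$, then $g(0)=0$ by the symmetry of $f$, and $g(1)=0$ by~\eqref{eq:normal}. Hence $Q_0\ge(2^{-1/2}-\pi^{-2})\int|g'|^2$.

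	\item If $|k|=1$, then $g(0)=0$ by~\eqref{eq:normal}. Hence $|g(1)|^2\le\int v\cdot\int|g'|^2/v$, and $\int v\le7/6<\sqrt2$. So $Q_k\ge c\int|g'|^2$.

	\item If $|k|\ge2$, we write $g(1)=\int(sg'+g)$. The Cauchy--Schwarz inequality gives
	\[
		|g(1)|^2\le\int_0^1\Big(s^2v+\frac{v^3}3\Big)ds\cdot\int_0^1\Big(\frac{|g'|^2}v+\frac{3|g|^2}{v^3}\Big)ds.
	\]
	The first factor is at most $\sqrt2\int_0^1\frac13(4s^2+1)\,ds=\frac79\sqrt2$. So $Q_k\ge c\int(|g'|^2+k^2|g|^2)$.
\end{itemize}
In the first two cases $g(0)=0$, so $\int|g'|^2$ also controls $\int|g|^2$. Summing over $k$ proves the lemma. \qed

\end{document}
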